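\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Restriction without curvature]{Fourier restriction and Bochner--Riesz estimates without curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
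We prove the Fourier restriction conjecture, away from the scaling line, for every compact smooth hypersurface of $\R^n$ with its affine surface measure. We also prove the Bochner--Riesz conjecture for every smooth hypersurface. The dimension is arbitrary, and no curvature, convexity or finite type condition is imposed. Both results come from a weighted $L^2$ inequality for dispersive equations with arbitrary polynomial symbols, which we deduce from the Hodge--Riemann relations.
\end{abstract}

\maketitle

\section{Introduction}

For $n\geq2$, let $\Sigma\subset\R^n$ be a compact $C^\infty$ hypersurface, possibly with boundary, with surface measure $\sigma$ and Gaussian curvature $K$. Its \emph{affine surface measure} is $d\mu:=|K|^{1/(n+1)}d\sigma$. This damping makes the restriction problem invariant under volume-preserving affine maps, and it is expected to compensate for any degeneracy of $\Sigma$.

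\begin{conjecture}[Affine restriction conjecture]\label{restriction}
Let $q>\frac{2n}{n-1}$ and $q>\frac{n+1}{n-1}p'$. Then
\[
\|\widehat{g\,d\mu}\|_{L^q(\R^n)}\leq C_{\Sigma,p,q}\|g\|_{L^p(\mu)}\qquad\text{for all }g\in L^p(\mu).
\]
\end{conjecture}

When $K$ does not vanish, this is Stein's restriction conjecture \cite{Stein} away from the scaling line $q=\frac{n+1}{n-1}p'$. The classical examples show that $q>\frac{2n}{n-1}$ and $q\geq\frac{n+1}{n-1}p'$ are necessary as soon as $\mu\neq0$. On the scaling line the inequality fails for some smooth plane curves \cite{Sjolin}, so that line must be omitted in this generality. There is a companion problem for multipliers, in which no damping is needed.

\begin{conjecture}[Bochner--Riesz conjecture for general hypersurfaces]\label{BR}
Let $P\in C^\infty(\R^n)$ be real and let $\chi\in C_c^\infty(\R^n)$ be supported where $\nabla P\neq0$. Then $\chi P_+^\lambda$ is a Fourier multiplier on $L^p(\R^n)$ whenever $1\leq p\leq\infty$ and
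\[
\lambda>\max\Big\{n\Big|\frac1p-\frac12\Big|-\frac12,\,0\Big\}.
\]
\end{conjecture}

For $n=2$, both statements are theorems of Sj\"olin \cite{Sjolin} from 1974. In higher dimensions the case of the sphere already implies the Kakeya maximal conjecture \cite{Bourgain,Tao}. For the development of the Kakeya problem, see \cite{Wolff,KT}, the polynomial methods of Hickman--Rogers \cite{HR} and \cite{HRZ,Zahl}, and the theorem of Wang--Zahl \cite{WZ}. A recent manuscript of OpenAI \cite{OpenAI} proves the local smoothing conjecture for the wave equation in all dimensions. It thereby settles the Kakeya maximal conjecture, and Conjectures \ref{restriction} and \ref{BR} for the sphere.

Less is known when the principal curvatures differ in sign or vanish. For negatively curved surfaces in $\R^3$, the restriction estimate was proved for $q>22/7$ in \cite{DW,GLX}; see \cite{CS,Hyp} for more recent work on such surfaces. For non-vanishing curvature of arbitrary signature in higher dimensions, partial ranges are given in \cite{BG,HI}. Results with affine surface measure have mostly concerned special classes of hypersurfaces \cite{CZ,CKZ,Oberlin}, although Li \cite{Li} proved $L^2$ estimates for all smooth surfaces in $\R^3$. Our main result removes these restrictions.

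\begin{theorem}\label{main}
Conjectures \ref{restriction} and \ref{BR} hold for every $n\geq2$.
\end{theorem}

To our knowledge, even the case $p=2$ of Conjecture \ref{restriction}, an affine Stein--Tomas theorem for $q>\frac{2(n+1)}{n-1}$, was open for general hypersurfaces when $n\geq4$. We do not address the scaling line for those hypersurfaces where it is expected to hold.

Conjecture \ref{BR} will follow from a square function estimate that places no condition on $\nabla P$. For $P(\xi)=|\xi|^2$ it is a form of Stein's square function conjecture.

\begin{theorem}\label{square}
Let $P\in C^\infty(\R^n)$ be real, $\chi\in C_c^\infty(\R^n)$ and $\varepsilon>0$. For all $T\geq1$,
\[
\Big\|\Big(\frac1T\int_{-T}^T|e^{itP(D)}\chi(D)f|^2dt\Big)^{1/2}\Big\|_{\frac{2n}{n-1}}\leq C_{P,\chi,\varepsilon}T^\varepsilon\|f\|_{\frac{2n}{n-1}}.
\]
\end{theorem}

\begin{corollary}\label{spectral}
Let $P$ and $\chi$ be as in Theorem \ref{square} and let $h\in H^s(\R)$ with $s>\frac12$. Then $\chi\cdot h(P)$ is an $L^p$ multiplier for $|\frac1p-\frac12|\leq\frac1{2n}$. If $\nabla P\neq0$ on the support of $\chi$, it is an $L^p$ multiplier whenever $n|\frac1p-\frac12|<s$.
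\end{corollary}

The proof uses weights that extend to quaternionic plurisuperharmonic functions of additional variables. In particular, time is extended to a variable $z\in\R^3$. We encode a solution $e^{itP(D)}f$ as an almost closed differential form. We then replace this form by a cohomologous one which is primitive for the metric given by the Hessian of the weight. By the Hodge--Riemann relations, the weighted mass of the new form is superharmonic in $z$, up to negligible errors. The positivity comes from the weight alone, which is why $P$ can be arbitrary.

Several ingredients are borrowed. According to the account in \cite{Rough}, the proof in \cite{OpenAI} uses fully nonlinear elliptic equations and compensated integrability, with a quaternionic argument; see also the exposition \cite{XWang}. We know that manuscript only at second hand, and we claim no novelty for the use of quaternionic potential theory or for Proposition \ref{majorant}. That theory is due to Alesker \cite{Alesker}. We use the operators of Baston and Wan--Wang \cite{Baston,WW} and the arguments of Bedford--Taylor \cite{BT76,BT82}. The K\"ahler identities below are a case of those found by Verbitsky \cite{Verbitsky}, and the spectral gap is obtained by Gromov's argument \cite{Gromov}. The twisting is that of Witten and of Landau--Ginzburg models \cite{Witten,CV}, and the superharmonicity is in the spirit of Berndtsson \cite{Berndtsson}. The new step is Theorem \ref{weighted}, with its proof in Sections \ref{primitive section} and \ref{proof section}.

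The remaining sections are arranged as follows:
\begin{itemize}
\item Section \ref{notation section} sets out the notation, and Section \ref{reduction section} derives the results above from a weighted inequality and a majorant construction.
\item Sections \ref{psh section} and \ref{Hodge section} supply the tools from potential theory and Hodge theory.
\item Section \ref{primitive section} constructs the primitive forms and proves the superharmonicity.
\item Section \ref{proof section} applies this to an explicit form and proves the weighted inequality.
\end{itemize}

\section{Notational conventions}\label{notation section}

We put $p_n:=\frac{2n}{n-1}$, so that $p_n/2$ and $n$ are conjugate exponents. Points of $\R^n$ are written $x=(x',t)\in\R^{n-1}\times\R$. The Fourier transform is normalised by $f(x)=\int\hat f(\xi)e^{ix\cdot\xi}d\xi$.

The constants $C$, and those implicit in $\lesssim$, $\sim$ and $O(\cdot)$, may depend on $n$, the exponents and $\varepsilon$. They may also depend on the fixed data $\Sigma$, $P$, $\chi$, except that in Theorem \ref{weighted} and its proof they depend on $P$ only through the number $N$. They never depend on the parameters $T$, $R$, $M$, $\kappa$, on the weights, or on the functions being estimated. We always take $T$ large. We write $A\lessapprox B$ for $A\lesssim(\log T)^CB$, and $A\approx B$ for $A\lessapprox B\lessapprox A$.

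\section{Reduction to weighted estimates}\label{reduction section}

Let $\W^n:=\R^n\times\C^n$, with points $Z=(x,y)$ and components $Z_j=(x_j,y_j)\in\R^3$. We identify $\R^n$ with $\{y=0\}$. A \emph{form} is a function with values in the complex exterior algebra generated by $e_j:=dy_j$ and $\bar e_j:=d\bar y_j$. The differentials $dx_j$ are never used. Define
\begin{equation}\label{d def}
d_0:=\sum_j\Big(\bar e_j\wedge\partial_{\bar y_j}-\frac i2e_j\wedge\partial_{x_j}\Big),\qquad
d_1:=\sum_j\Big(e_j\wedge\partial_{y_j}-\frac i2\bar e_j\wedge\partial_{x_j}\Big).
\end{equation}
These are anticommuting odd derivations of square zero. Let $J$ be the antilinear algebra automorphism with $Je_j=\bar e_j$ and $J\bar e_j=-e_j$. Then $Jd_0=-d_1J$ and $Jd_1=d_0J$.

A $2$-form is \emph{non-negative} if at each point it is a sum of terms $\theta\wedge J\theta$ with $\theta$ of degree one. It is \emph{positive} if, in addition, these $\theta$ and $J\theta$ span all $1$-forms.

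\begin{definition}
A continuous real function $u$ is \emph{plurisuperharmonic} if $\Omega_u:=d_0d_1u$ is non-negative in the sense of distributions. A \emph{$T$-weight} is a plurisuperharmonic function $u$ on $\W^n$ such that
\begin{equation}\label{temperate}
T^{-1}\leq u\leq1\qquad\text{and}\qquad u(Z+Z')\leq(1+|Z'|)^{4n}u(Z).
\end{equation}
\end{definition}

By \eqref{temperate} and Minkowski's inequality,
\begin{equation}\label{convolution}
\|k*f\|_{L^2(u^{\pm1})}\leq\|(1+|\cdot|)^{2n}k\|_1\|f\|_{L^2(u^{\pm1})},
\end{equation}
both on $\R^n$ and on each hyperplane $\{t=\mathrm{const}\}$. The heart of the paper is the following inequality.

\begin{theorem}\label{weighted}
Let $P$ be a real polynomial on $\R^{n-1}$ whose degree and coefficients are bounded by $N$. Then
\[
\frac1T\int_{-T}^T\int_{\R^{n-1}}|e^{itP(D)}f(x')|^2u(x',t)\,dx'dt\lessapprox\int_{\R^{n-1}}|f(x')|^2u(x',0)\,dx'
\]
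whenever $u$ is a $T$-weight and $\hat f\in L^2$ is supported in the unit ball.
\end{theorem}

It is useful because there are many weights. Let $\rho(x):=(1+|x|)^{-4n}$.

\begin{proposition}\label{majorant}
Let $F\geq0$ be supported in $[-T,T]^n$, with $\|F\|_n=1$. There is a $T$-weight $u$ such that $F*\rho\lesssim u$ on $\R^n$ and $\|u\|_{L^n(Q)}\lessapprox1$ for every cube $Q\subset\R^n$ of side $O(T)$.
\end{proposition}

In the rest of this section we assume these two statements and prove the results of the introduction. We use that $|\Psi|^2\lesssim|\Psi|^2*\rho$ when $\widehat\Psi$ is supported in a fixed ball.

\begin{proof}[Proof of Theorem \ref{square}]
For $|t|\leq T$, the kernel of $e^{itP(D)}\chi(D)$ decays rapidly outside a ball of radius $O(T)$. By the usual localisation, it is enough to bound the norm over $Q=[-T_1,T_1]^n$, with $T\leq T_1\lesssim T$, when $f$ is supported in $Q$ and $\|f\|_{p_n}=1$. Then $\|f\|_2\lesssim T^{1/2}$.

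Split $\chi$ into $O(T^{n\varepsilon})$ bump functions $\chi_\tau$ at scale $T^{-\varepsilon}$. Fix one of them and translate its centre to the origin. On its support, $P$ differs by $O(T^{-3})$ from a Taylor polynomial $P_\tau$ whose degree and coefficients are $O(1)$. By Plancherel's theorem and Bernstein's inequality, replacing $P$ by $P_\tau$ changes the square function by $O(1)$ in $L^{p_n}$.

Let $\cG$ be the resulting square function. Choose $F\geq0$, supported in $Q$, with $\|F\|_n=1$ and $\|\cG\|_{L^{p_n}(Q)}^2=\int F\cG^2$. Let $u$ be the $T_1$-weight given by Proposition \ref{majorant}. It is also a $T_1$-weight on $\W^{n+1}$, independent of the last variable. Theorem \ref{weighted} in dimension $n+1$, \eqref{convolution} and H\"older's inequality give
\[
\int F\cG^2\lesssim\int u\,\cG^2\lessapprox\int u|\chi_\tau(D)f|^2\lesssim T^{4n\varepsilon}\int_Qu|f|^2\lessapprox T^{4n\varepsilon}.
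\]
It remains to sum in $\tau$ and rename $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spectral} and Conjecture \ref{BR}]
Write $h=\sum h_T$ over dyadic $T\geq1$, with $\hat h_T$ supported in $[-T,T]$ and $\|h_T\|_2\lesssim T^{-s}\|h\|_{H^s}$. By Fourier inversion, Cauchy--Schwarz and Theorem \ref{square}, the multiplier $\chi h_T(P)$ has norm $\lesssim T^{1/2+\varepsilon}\|h_T\|_2$ on $L^{p_n}$. Summation, duality and interpolation give the first assertion.

If $\nabla P\neq0$ on the support of $\chi$, then $\|\chi h_T(P)\|_2\lesssim\|h_T\|_2$. The kernel decays rapidly outside a ball of radius $O(T)$, so the norm on $L^\infty$ is $\lesssim T^{n/2}\|h_T\|_2$. Interpolation with the $L^{p_n}$ bound, and duality, give the second assertion. Conjecture \ref{BR} follows because $r_+^\lambda$ is locally in $H^s(\R)$ for $s<\lambda+\frac12$.
\end{proof}

For Conjecture \ref{restriction}, we may suppose that $\Sigma$ is the graph of some $P\in C^\infty(\R^{n-1})$ over the unit ball. Put
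\[
H:=|\det\nabla^2P|,\qquad Eg(x):=\int g(\xi)e^{i(x'\cdot\xi+tP(\xi))}d\xi,
\]
so that $d\mu\sim H^{1/(n+1)}d\xi$. Let $0<\kappa\leq1$.

\begin{lemma}\label{local}
If $g$ is supported in $\{|\xi|\leq2,\ H\geq\kappa\}$ and $B_R$ is a ball of radius $R\geq1/\kappa$, then $\|Eg\|_{L^{p_n}(B_R)}\lesssim R^\varepsilon\kappa^{-\frac1{2n}}\|g\|_{p_n}$.
\end{lemma}

\begin{proof}
We may assume that $\|g\|_{p_n}=1$, that $R$ is large and that $B_R$ is centred at the origin. At the cost of a factor $R^{n\varepsilon}$, we may also assume that $g$ is supported in a ball of radius $R^{-\varepsilon}$, which we translate to the origin. Replace $P$ by a Taylor polynomial of degree $O(1)$ that is within $O(R^{-2n})$ of it in $C^2$ on this ball, and mollify $g$ at scale $R^{-2n}$. This changes $Eg$ by $O(R^{1-2n})$ on $B_R$, which is harmless. Now $P$ is a polynomial as in Theorem \ref{weighted}, $H\gtrsim\kappa$ on the support of $g$, and $\|g\|_{C^k}\lesssim_kR^{C_k}$.

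For $t\geq1$, stationary phase gives
\[
|Eg(x',t)|\lesssim t^{-\frac{n-1}2}\sum_{\xi\in\operatorname{supp}g:\ \nabla P(\xi)=-x'/t}H(\xi)^{-1/2}|g(\xi)|+R^Ct^{-\frac{n+1}2},
\]
and $|Eg(x',t)|\lesssim R^C|x'|^{-2n}$ for $|x'|\geq Ct$. The sum has $O(1)$ terms by B\'ezout's theorem. Let $T$ be a sufficiently large fixed power of $R$. Changing variables from $x'$ to $\xi$, we obtain
\begin{equation}\label{far}
\int_{T/2}^T\int_{|x'|\leq CT}|Eg|^{p_n}\lesssim\kappa^{1-p_n/2},\qquad\int_{T/2}^T\int_{|x'|\geq CT}|Eg|^2\lesssim1.
\end{equation}

Choose $F\geq0$, supported in $B_R$, with $\|F\|_n=1$ and $\|Eg\|_{L^{p_n}(B_R)}^2=\int F|Eg|^2$, and take $u$ from Proposition \ref{majorant}. Since $|Eg|\lesssim1$, the region $|t|\geq T$ contributes $O(1)$ to $\int(F*\rho)|Eg|^2$. Apply Theorem \ref{weighted} with $2T$ in place of $T$ and the origin of time moved to a point of $[T/2,T]$, and average over that point. This gives
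\[
\int F|Eg|^2\lesssim1+\int_{|t|\leq T}u|Eg|^2\lessapprox1+\int_{T/2\leq t\leq T}u|Eg|^2\lessapprox\kappa^{-1/n},
\]
where the last step uses H\"older's inequality and \eqref{far}.
\end{proof}

Next we run Tao's $\varepsilon$-removal argument \cite{Tao}, keeping track of $\kappa$.

\begin{lemma}\label{global}
If $q>p_n$ and $g$ is supported in $\{|\xi|\leq1,\ H\geq\kappa\}$, then $\|Eg\|_q\lesssim\kappa^{-\frac1{2n}-\varepsilon}\|g\|_{p_n}$.
\end{lemma}

\begin{proof}
Let $\|g\|_{p_n}=1$. We claim that if $Y$ is a union of $M\geq C/\kappa$ unit lattice cubes, then
\begin{equation}\label{cubes}
\|Eg\|_{L^{p_n}(Y)}\lesssim M^\varepsilon\kappa^{-\frac1{2n}}.
\end{equation}
Granting this, and renaming $\varepsilon$, the $j$th largest of the numbers $c_Q:=\int_Q|Eg|^{p_n}$, with $Q$ a unit lattice cube, is $\lesssim j^{-1}(j/\kappa)^\varepsilon\kappa^{-p_n/(2n)}$. Bernstein's inequality gives $\|Eg\|_q^q\lesssim\sum_Qc_Q^{q/p_n}$, and the lemma follows.

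To prove \eqref{cubes}, fix large constants $C_0$ and $k$, and put $R_0:=M$ and $R_{i+1}:=R_i^{C_0}$. For the centre $x$ of each cube, let $i\in\{0,\dots,k-1\}$ be least such that $B(x,R_{i+1})$ contains at most $M^{(i+1)/k}$ centres. Then $B(x,R_i)$ contains at least $M^{i/k}$ centres. Among the centres with a given $i$, select a maximal $3R_i$-separated set. Each selected point has at most $M^{1/k}$ selected points within distance $R_{i+1}/2$. By greedy colouring, $Y$ is covered by $O(kM^{1/k})$ families of at most $M$ balls $B(x_j,R)$, where in each family $R=4R_i$ and the centres are $\gtrsim R^{C_0}$-separated.

Fix one family. Let $\vartheta$ be a cutoff equal to one on the support of $g$, supported in $\{|\xi|\leq\frac32,\ H\geq\kappa/2\}$, with derivatives bounded by powers of $1/\kappa$. Let $S_jg$ be the mollification at scale $R^{-3n}$ of $e^{ix_j\cdot(\xi,P(\xi))}\vartheta g$. For $|x|\leq R$,
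\[
Eg(x_j+x)=ES_jg(x)+O(R^{1-3n}).
\]
The kernel of $S_jS_l^*$ is an oscillatory integral over the region $H\geq\kappa/2$. For $j\neq l$, stationary phase bounds it by $O(R^C|x_j-x_l|^{-1/2})$, which is $O(1/M)$ if $C_0$ is large. Hence $g\mapsto(S_jg)_j$ is bounded from $L^2$ to $\ell^2L^2$. It is also bounded from $L^\infty$ to $\ell^\infty L^\infty$, so $\sum_j\|S_jg\|_{p_n}^{p_n}\lesssim1$.

Apply Lemma \ref{local} to each $S_jg$, with $\kappa/4$ in place of $\kappa$, and sum over the balls and the families. Since $R\lesssim M^{C_0^k}$, we obtain \eqref{cubes} by taking $k$ large and then taking the exponent in Lemma \ref{local} small.
\end{proof}

\begin{proof}[Proof of Conjecture \ref{restriction}]
For dyadic $\kappa\lesssim1$, let $g_\kappa$ be the restriction of $g$ to $\{\kappa\leq H<2\kappa\}$. Since $\frac1{n+1}-\frac1{2n}=\frac1{(n+1)p_n}$, Lemma \ref{global} gives
\begin{equation}\label{dyadic}
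\|\widehat{g_\kappa d\mu}\|_q\lesssim\kappa^{-\varepsilon}\|g_\kappa\|_{L^{r}(\mu)}
\end{equation}
for $r=p_n$ and all $q>p_n$. By interpolation with the trivial $L^1\to L^\infty$ bound, and H\"older's inequality, \eqref{dyadic} holds whenever $q>p_n$ and $q>\frac{n+1}{n-1}r'$. Given $(p,q)$ as in the conjecture, we can choose such an $r<p$. As $\mu\{H<2\kappa\}\lesssim\kappa^{1/(n+1)}$, we have $\|g_\kappa\|_{L^r(\mu)}\lesssim\kappa^c\|g\|_{L^p(\mu)}$ for some $c>0$. Take $\varepsilon<c$ and sum in $\kappa$.
\end{proof}

\section{Basic properties of plurisuperharmonic functions}\label{psh section}

\subsubsection*{Positive forms}
A form of top degree is identified with its coefficient of $\prod_je_j\wedge\bar e_j$, and is integrated against Lebesgue measure. The $J$-invariant $2$-forms correspond to quaternionic Hermitian matrices. By the spectral theorem, each can be written as $\Omega=\sum_j\lambda_j\theta_j\wedge J\theta_j$, where $\lambda_j\in\R$ and the $\theta_j,J\theta_j$ form an orthonormal basis. The form is non-negative exactly when all $\lambda_j\geq0$, and $\Omega^n=n!\prod\lambda_j$. It follows that a product of $n$ non-negative $2$-forms is non-negative.

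For $\Omega=\Omega_u$ one has $\sum\lambda_j=-\frac14\Delta u$. If $u$ depends only on $Z_j$, then
\begin{equation}\label{Laplace}
\Omega_u=-\tfrac14\Delta u\;e_j\wedge\bar e_j.
\end{equation}
Since $d_0u=Jd_1u$ for real $u$, the chain rule gives
\begin{equation}\label{chain}
\Omega_{\Psi(u_1,u_2)}\geq(\partial_1\Psi)\,\Omega_{u_1}+(\partial_2\Psi)\,\Omega_{u_2}\qquad\text{for smooth concave }\Psi.
\end{equation}
Plurisuperharmonicity is a local property. It is preserved by translations, positive linear combinations and locally uniform limits. By \eqref{chain} and smoothing, it is also preserved by taking the minimum of two functions.

\begin{lemma}[Comparison principle]\label{comparison}
Let $v$ and $w$ be plurisuperharmonic on $\W^n$, with locally bounded second derivatives. If $\{v>w\}$ is bounded, then $\int_{\{v>w\}}\Omega_w^n\leq\int\Omega_v^n$.
\end{lemma}

\begin{proof}
Let $\phi:=v-w$ and $\Theta:=\sum_{j=0}^{n-1}\Omega_v^j\wedge\Omega_w^{n-1-j}$. Let $\zeta:\R\to[0,1]$ be smooth, non-decreasing and zero on $(-\infty,0]$. An integration by parts, justified by mollification, gives
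\[
\int\zeta(\phi)(\Omega_v^n-\Omega_w^n)=\int\zeta(\phi)\,d_0d_1\phi\wedge\Theta=\int\zeta'(\phi)\,d_1\phi\wedge Jd_1\phi\wedge\Theta\geq0.
\]
Now let $\zeta$ increase to the indicator function of $(0,\infty)$.
\end{proof}

\subsubsection*{The potential of a tube}
Let $0\leq\psi_T\leq1$ be a smooth function on $\R^3=\R\times\C$ that equals one on $[-T,T]\times\{|y|\leq1\}$ and is supported in the double of this tube. Let $\Phi_T$ be its Newtonian potential. Direct integration shows that
\begin{equation}\label{tube}
-\Delta\Phi_T=\psi_T,\qquad0\leq\Phi_T\lesssim\log T,\qquad\Phi_T+T|\nabla\Phi_T|\lesssim1\ \text{ outside }B(0,4T).
\end{equation}

\begin{proof}[Proof of Proposition \ref{majorant}]
Put $F_1(x,y):=(F*\varphi_1)(x)\varphi_2(y)$, where $\varphi_1,\varphi_2\geq0$ are bump functions equal to one on the unit ball. Then $F_1$ is supported in $B(0,CT)$, and $\|F_1\|_{C^2}+\|\nabla^2F_1\|_{L^n(\W^n)}\lesssim1$. Define
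\[
v:=\inf\{w:\ w\text{ is plurisuperharmonic on }\W^n\text{ and }w\geq F_1\}.
\]
By \eqref{Laplace}, each function $C\min\{1,T/|Z_j|\}$ is a competitor. So $0\leq v\lesssim1$, and $v$ tends to zero at infinity.

If $w$ is a competitor, so is $w(\cdot+Z)+C|Z|$. Thus $v$ is Lipschitz. The competitors are closed under minima, so by Dini's theorem $v$ is a locally uniform limit of competitors, and is plurisuperharmonic. Next, $\frac12(v(\cdot+Z)+v(\cdot-Z))+C|Z|^2$ is a competitor, which shows that $\nabla^2v\geq-C$. As $\Delta v\leq0$, all second derivatives of $v$ are bounded.

We claim that $\Omega_v^n=0$ almost everywhere on $\{v>F_1\}$. If not, there is a point $Z_0$ in this set at which $v$ has a second order Taylor polynomial $v_0$ with $\Omega_{v_0}$ positive. For small $a>0$, the polynomial $v_1:=v_0+a(|Z-Z_0|^2-r^2/2)$ is plurisuperharmonic. For small $r$, it exceeds $F_1$ on $B(Z_0,r)$ and exceeds $v$ near the boundary of this ball, while $v_1(Z_0)<v(Z_0)$. Replacing $v$ by $\min\{v,v_1\}$ in the ball then contradicts the definition of $v$.

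On $\{v=F_1\}$ we have $\nabla^2v=\nabla^2F_1$ almost everywhere. Therefore $\int\Omega_v^n\lesssim1$. For $s>0$ and $Z^0\in\W^n$, apply Lemma \ref{comparison} with
\[
w:=\frac s2+\frac{s}{C\log T}\sum_j\Phi_T(Z_j-Z_j^0),
\]
where $C$ is chosen so that $s/2\leq w\leq s$. Let $\mathcal Q:=[-T,T]^n\times\{|y|\leq1\}$. By \eqref{Laplace}, $\Omega_w^n\gtrsim(s/\log T)^n$ on $Z^0+\mathcal Q$, and so
\[
|\{v>s\}\cap(Z^0+\mathcal Q)|\lessapprox s^{-n}.
\]
Integrating over $T^{-1}\leq s\lesssim1$ gives $\|v\|_{L^n(Z^0+\mathcal Q)}\lessapprox1$, uniformly in $Z^0$.

Finally, let $u:=T^{-1}+c\,v*(1+|Z|)^{-4n}$, with $c$ a small constant. This is a $T$-weight, and $u\gtrsim F*\rho$ on $\R^n$ because $v\geq F_1$. By Minkowski's inequality, $\|u\|_{L^n(Z^0+\mathcal Q)}\lessapprox1$. By \eqref{temperate}, this implies the required bound on $\R^n$.
\end{proof}

\section{Twisted Hodge theory}\label{Hodge section}

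\subsubsection*{Linear algebra}
Consider the exterior algebra on $m$ pairs of generators, with a positive form $\omega=\sum_{j=1}^m\theta_j\wedge J\theta_j$. Declaring the $\theta_j,J\theta_j$ orthonormal defines an inner product $\langle\cdot,\cdot\rangle_\omega$, for which $J$ is an isometry. The substitution $\theta_j\mapsto e_j$, $J\theta_j\mapsto\bar e_j$ commutes with $J$. On forms of type $(r,s)$, the map $J$ is complex conjugation multiplied by $(-1)^s$. The pointwise algebra of K\"ahler geometry \cite[\S1.2]{Huybrechts} therefore takes the following form.

Let $L:=\omega\wedge$ and let $\Lambda$ be its adjoint. Then $[L,\Lambda]=k-m$ in degree $k$, and $L^j$ is an isomorphism from degree $m-j$ to degree $m+j$. A form $b$ of degree $k\leq m$ is \emph{primitive} if $L^{m-k+1}b=0$, and then $\Lambda L^ib=i(m-k-i+1)L^{i-1}b$. Every form is an orthogonal sum of terms $L^ib$ with $b$ primitive. With $\epsilon_k:=(-1)^{k(k-1)/2}$, the rule
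\[
{*}L^ib:=\epsilon_k\frac{i!}{(m-k-i)!}L^{m-k-i}b
\]
defines an isometric involution, and forms of equal degree satisfy
\begin{equation}\label{Weil}
a\wedge J{*}a'=\langle a,a'\rangle_\omega\,dV,\qquad dV:=\omega^m/m!.
\end{equation}
In particular, we have the \emph{Hodge--Riemann relations}
\begin{equation}\label{HR}
\epsilon_k\,\omega^{m-k}\wedge b\wedge Jb=(m-k)!\,|b|_\omega^2\,dV\qquad\text{for primitive $b$ of degree $k$.}
\end{equation}

\subsubsection*{The twisted complex}
Let $X:=\R^{n-1}\times\D^m$, where $\D\subset\C$ is a disc and $m\geq n-1$. Define $d_0,d_1$ on $X$ by \eqref{d def}, reading $\partial_{x_j}$ as zero when $y_j$ has no accompanying real variable. For a holomorphic polynomial $G(y)$, put
\[
\sd_0:=d_0-\partial G\wedge,\qquad\sd_1:=d_1-\overline{\partial G}\wedge.
\]
Both $d_0$ and $d_1$ annihilate $\partial G$ and $\overline{\partial G}$, so $\sd_0$ and $\sd_1$ anticommute and have square zero. Since $J\partial G=\overline{\partial G}$ and $J\overline{\partial G}=-\partial G$, for $a$ of degree $k$ we have
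\begin{equation}\label{Leibniz}
\begin{aligned}
d_0(a\wedge Jb)&=\sd_0a\wedge Jb+(-1)^ka\wedge J\sd_1b,\\
d_1(a\wedge Jb)&=\sd_1a\wedge Jb-(-1)^ka\wedge J\sd_0b.
\end{aligned}
\end{equation}

Let $U$ be a smooth real function on $X$ and let $B\geq1$. We assume:
\begin{itemize}
\item[(H1)] $\omega:=d_0d_1U$ is positive and $|d_1U|_\omega\leq B$;
\item[(H2)] there is a smooth proper function $\varrho:X\to[0,\infty)$ with $|d_1\varrho|_\omega$ bounded.
\end{itemize}
Let $L^2$ be the space of forms with $\|a\|^2:=\int_X|a|_\omega^2\,dV<\infty$.

Suppose that the forms on the right of either line of \eqref{Leibniz} lie in $L^2$, with derivatives taken in the sense of distributions, and that the total degree is $2m$. Then that right-hand side has integral zero. Indeed, \eqref{Leibniz} remains valid by mollification, and we may integrate it against a cutoff $\zeta(\varrho/r)$ and let $r\to\infty$. We refer to this as \emph{Stokes' formula}.

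\begin{lemma}\label{Kahler}
On $C_c^\infty(X)$, the formal adjoints satisfy
\begin{equation}\label{identities}
\sd_0^*=-[\Lambda,\sd_1],\qquad\sd_1^*=[\Lambda,\sd_0].
\end{equation}
There is an operator $\Box$, commuting with $L$, $\Lambda$, $\sd_i$ and $\sd_i^*$, such that $\sd_i\sd_j^*+\sd_j^*\sd_i=\delta_{ij}\Box$. Moreover,
\begin{equation}\label{gap}
\|a\|^2\lesssim B^2\langle\Box a,a\rangle\qquad\text{if }\deg a\neq m.
\end{equation}
\end{lemma}

\begin{proof}
Each $\sd\in\{\sd_0,\sd_1\}$ commutes with $L$. If $b$ is primitive of degree $k$, it follows that $\sd b=b_++Lb_-$ with $b_\pm$ primitive. The formulas above then give
\[
[\Lambda,\sd]L^ib=-iL^{i-1}b_++(m-k-i+1)L^ib_-=(-1)^{k+1}{*}\sd{*}L^ib.
\]
By \eqref{Weil} and Stokes' formula, on forms of degree $l$ we have $\sd_0^*=(-1)^l{*}\sd_1{*}$ and $\sd_1^*=-(-1)^l{*}\sd_0{*}$. This proves \eqref{identities}.

The anticommutation relations follow on commuting $\Lambda$ with $\sd_i\sd_j+\sd_j\sd_i=0$, and they imply that $\Box$ commutes with $\sd_i$ and $\sd_i^*$. The adjoint of the first identity in \eqref{identities} is $[L,\sd_1^*]=\sd_0$. Hence $[L,\Box]=\sd_1\sd_0+\sd_0\sd_1=0$, and $[\Lambda,\Box]=0$ on taking adjoints.

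For \eqref{gap}, note that $La=\sd_0(d_1U\wedge a)+d_1U\wedge\sd_0a$. Therefore
\[
|\langle La,b\rangle|\leq B\big(\|a\|\langle\Box b,b\rangle^{1/2}+\langle\Box a,a\rangle^{1/2}\|b\|\big).
\]
Apply this to the pairs $(a,La)$ and $(\Lambda a,a)$. As $\Box$ commutes with $L$ and $\Lambda$, it preserves the decomposition into terms $L^ib$, on which $\Lambda L$ and $L\Lambda$ act by bounded scalars. We obtain
\[
\|La\|^2+\|\Lambda a\|^2\lesssim B\|a\|\langle\Box a,a\rangle^{1/2}.
\]
Since $\|\Lambda a\|^2-\|La\|^2=(\deg a-m)\|a\|^2$, this gives \eqref{gap}.
\end{proof}

We need the following version of the hard Lefschetz theorem.

\begin{proposition}\label{Lefschetz}
Let $j\geq1$ and let $c$ have degree $m+1+j$, with $c,\sd_0c,\sd_1c\in L^2$. There is a form $\beta$ of degree $m-1-j$ such that $\beta$, $\sd_0\beta$, $\sd_1\beta$ and $\sd_0\sd_1\beta$ have norm $\lesssim B^2\|c\|$, and
\[
\|c-L^j\sd_0\sd_1\beta\|\lesssim B(\|\sd_0c\|+\|\sd_1c\|).
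\]
\end{proposition}

\begin{proof}
The symbol of $\sd_0+\sd_0^*$ at a real covector $d\phi$ has norm $|d_0\phi|_\omega=|d_1\phi|_\omega$. This norm defines a Riemannian metric on $X$, which is complete by (H2). By Chernoff's theorem \cite{Chernoff}, every power of $\sd_0+\sd_0^*$ is essentially self-adjoint on $C_c^\infty$. Thus the closure of $\Box$ is self-adjoint, and $C_c^\infty$ is dense in $\mathcal C:=\bigcap_k\operatorname{Dom}\Box^k$. The operators $L,\Lambda,\sd_i,\sd_i^*$ commute with $\Box$ and are dominated by $(1+\Box)^{1/2}$. They therefore extend to $\mathcal C$ with the same identities, and commute with the spectral projections of $\Box$. By \eqref{gap}, $\Box^{-1}$ has norm $O(B^2)$ in every degree other than $m$.

On $(\ker\Box)^\perp$, the operators $\gamma_i:=\sd_i\Box^{-1/2}$ extend to contractions satisfying
\[
\gamma_i\gamma_l+\gamma_l\gamma_i=0,\qquad\gamma_i\gamma_l^*+\gamma_l^*\gamma_i=\delta_{il}.
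\]
So $\Pi:=\gamma_0\gamma_1\gamma_1^*\gamma_0^*$ is the orthogonal projection onto $\cZ:=\ker\gamma_0\cap\ker\gamma_1$, and $1-\Pi=\gamma_0^*\gamma_0+\gamma_0\gamma_0^*\gamma_1^*\gamma_1$. Testing against $\mathcal C$ shows that $\gamma_ic=\Box^{-1/2}\sd_ic$. Hence
\[
\|c-\Pi c\|\lesssim B(\|\sd_0c\|+\|\sd_1c\|).
\]

The operator $L$ preserves $\cZ$, and its adjoint there is $\Pi\Lambda$. If $a\in\cZ$ has degree $k$, then \eqref{identities} gives $\gamma_0\Lambda a=-\gamma_1^*a$ and $\gamma_1\Lambda a=\gamma_0^*a$. It follows that $(1-\Pi)\Lambda a=\gamma_1^*\gamma_0^*a$, which has norm $\|a\|$. Therefore
\[
\|\Pi\Lambda a\|^2-\|La\|^2=(k-m-1)\|a\|^2;
\]
that is, $[L,\Pi\Lambda]=k-m-1$ on the part $\cZ^k$ of degree $k$. So $L$ and its adjoint generate a representation of $\mathfrak{sl}_2$ on $\cZ$, with finitely many weights and with weight zero in degree $m+1$. Consequently $L^j:\cZ^{m+1-j}\to\cZ^{m+1+j}$ is bijective, and its inverse has norm $O(1)$.

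Write $\Pi c=L^ja$ with $a\in\cZ^{m+1-j}$, and put $\beta:=\Box^{-1}\gamma_1^*\gamma_0^*a$. Then $\sd_0\sd_1\beta=\Pi a=a$. The bounds on $\beta$ and $\sd_i\beta$ follow from \eqref{gap} in degree $m-1-j$.
\end{proof}

\section{Finding primitive forms}\label{primitive section}

Fix $P$ and $u$ as in Theorem \ref{weighted}. After convolving $u$ with a bump function, we may assume that it is smooth, with $|\nabla^ku|\lesssim_ku$.

\subsection*{The total space}
We adjoin $n-1$ complex variables $\eta=(y_{n+1},\dots,y_{2n-1})$, which have no accompanying real variables. They will represent the frequency. Let $m:=2n-2$ and $y':=(y_1,\dots,y_{n-1})$, and let $\D$ be the disc of radius $T^2$. We work on $\cB\times X$, where
\[
z=(t,y_n)\in\cB:=\{|z|<10T\}\subset\R^3,\qquad(x',y',\eta)\in X=\R^{n-1}\times\D^m.
\]
Define $\sd_0$ and $\sd_1$ on this space using
\begin{equation}\label{G}
G(y):=\tfrac12\big(y'\cdot\eta+y_nP(\eta)\big).
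\end{equation}
The identities \eqref{Leibniz} still hold. Each form can be written uniquely as
\begin{equation}\label{components}
\alpha=a+e_n\wedge b+\bar e_n\wedge b'+e_n\wedge\bar e_n\wedge c,
\end{equation}
where $a,b,b',c$ are forms on $X$ depending on $z$. We call $a$ the \emph{fibre part} of $\alpha$. The operators of Section \ref{Hodge section}, acting on $X$ with $z$ fixed, are now written $d_i^X$ and $\sd_i^X$.

\subsection*{The metric}
We modify $u$ so that its Hessian becomes positive and the fibres become complete. Put $\delta:=1/\log T$ and
\[
\ell(y):=\log\frac{T^5}{1+|y|^2},\qquad s(w):=4-\log(1-|w|^2)\quad(w\in\C,\ |w|<1).
\]
Define
\[
U:=u^{1-\delta}\ell^\delta+\frac1T\sum_{j\neq n}\frac1{s(y_j/T^2)},\qquad\Omega:=d_0d_1U,
\]
and let $\omega$ be the fibre part of $\Omega$. Since $\ell\sim\log T$ and $T^{-1}\leq u\leq1$, we have $U\sim u$. All derivatives of $u^{1-\delta}\ell^\delta$ are $O(u)$. The form $\Omega_\ell$ is the Fubini--Study form, so \eqref{chain} gives
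\[
\Omega_{u^{1-\delta}\ell^\delta}\gtrsim\frac{u}{(\log T)^2(1+|y|^2)^2}\sum_je_j\wedge\bar e_j.
\]
For the second part of $U$, we compute
\[
\nu(w):=-\partial_w\partial_{\bar w}\frac1s=\frac{1-2|w|^2/s}{s^2(1-|w|^2)^2}\gtrsim1+\Big|\partial_w\frac1s\Big|^2+|\partial_w\log s|^2.
\]
Let $\Omega_0:=e_n\wedge\bar e_n+\sum_{j\neq n}\nu(y_j/T^2)\,e_j\wedge\bar e_j$. Neither $\Omega_0$ nor the second part of $U$ depends on $z$. We deduce the following properties.
\begin{itemize}
\item[(I)] $T^{-C}\Omega_0\leq\Omega\leq T^C\Omega_0$.
\item[(II)] If $V$ is a $z$-derivative of $U$ of order $k\geq0$, then $V$, $d_iV$ and $d_0d_1V$ have pointwise $\Omega_0$-norm $\lesssim_kT^{C_k}$.
\item[(III)] Where $|y|\lessapprox1$, we have $\omega\approx u\sum_{j\neq n}e_j\wedge\bar e_j$.
\item[(IV)] Each fibre satisfies (H1) with $B=T^C$. It satisfies (H2) with $\varrho=(1+|x'|^2)^{1/2}+\sum_{j\neq n}\log s(y_j/T^2)$.
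\end{itemize}

\subsection*{Moderate and negligible forms}
Let $\cH$ be the Hilbert space of forms $a$ on $X$ for which $a$, $d_0^Xa$, $d_1^Xa$ and $d_0^Xd_1^Xa$ are square integrable with respect to the fibre part of $\Omega_0$. This space does not depend on $z$. Its norm changes by a factor of at most $T^C$ if we use $\omega$ and $\sd_i^X$ instead.

\begin{definition}
A form \eqref{components} is \emph{moderate} if $a,b,b',c$ are smooth maps $\cB\to\cH$ whose derivatives of each order $k\geq0$ have norm $\lesssim_kT^{C_k}$. It is \emph{negligible} if these norms are $\lesssim_{k,A}T^{-A}$ for every $A$. We write $\alpha\equiv\alpha'$ if the difference is negligible. For scalar functions of $z$, the symbol $\equiv$ means equality up to $O_A(T^{-A})$ for every $A$, uniformly in $z$.
\end{definition}

The operators $d_i^X$ are bounded on $\cH$. So is multiplication by any form $\theta$ for which $\theta$, $d_i^X\theta$ and $d_0^Xd_1^X\theta$ are bounded. By (II) and \eqref{G}, both classes of forms are therefore preserved by $\sd_0$ and $\sd_1$, and by multiplication by $U$, $d_iU$ and $\Omega$.

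\begin{lemma}\label{parameters}
Let $j\geq1$, and let $c$ be a moderate form on $X$ of degree $m+1+j$ with $\sd_0^Xc\equiv\sd_1^Xc\equiv0$. There is a moderate form $\beta$ on $X$ such that $c\equiv L^j\sd_0^X\sd_1^X\beta$.
\end{lemma}

\begin{proof}
In the relevant degrees, consider the bounded operators
\[
\mathsf A:=L^j\sd_0^X\sd_1^X:\cH\to\cH,\qquad\mathsf B:=(\sd_0^X,\sd_1^X):\cH\to\cH\oplus\cH.
\]
They satisfy $\mathsf{BA}=0$. They are smooth in $z$, and each derivative is bounded by a power of $T$.

By Proposition \ref{Lefschetz}, every $h\in\cH$ of degree $m+1+j$ can be written $h=\mathsf Ah_1+h_2$ with $\|h_1\|_\cH\leq T^C\|h\|_\cH$ and $\|h_2\|\leq T^C\|\mathsf Bh\|$. Since $\mathsf Bh_2=\mathsf Bh$, we also have $\|h_2\|_\cH\leq T^C\|\mathsf Bh\|_\cH$. Pairing the decomposition with $h$ in $\cH$ gives
\[
\|h\|_\cH\leq T^C(\|\mathsf A^*h\|_\cH+\|\mathsf Bh\|_\cH),
\]
where adjoints are now taken in $\cH$. Hence $\mathsf N:=\mathsf{AA}^*+\mathsf B^*\mathsf B\geq T^{-C}$, and each $z$-derivative of $\mathsf N^{-1}$ is bounded by a power of $T$. As $\mathsf{BA}=0$, the operator $\mathsf N$ commutes with $\mathsf B^*\mathsf B$. Therefore
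\[
c=\mathsf A(\mathsf A^*\mathsf N^{-1}c)+\mathsf N^{-1}\mathsf B^*\mathsf Bc.
\]
The form $\beta:=\mathsf A^*\mathsf N^{-1}c$ is moderate, and the last term is negligible.
\end{proof}

\subsection*{Superharmonicity}
We can now choose a representative adapted to the weight.

\begin{proposition}\label{superharmonic}
Let $\alpha$ be a moderate form of degree $m$ with $\sd_0\alpha\equiv\sd_1\alpha\equiv0$, and let $a$ be its fibre part. There is a moderate form $\beta$ on $X$ such that $\tilde a:=a-\sd_0^X\sd_1^X\beta$ satisfies $L\tilde a\equiv0$, and the smooth real function
\[
\cU(z):=\epsilon_m\int_XU\,\tilde a\wedge J\tilde a
\]
satisfies $\Delta\cU\leq C_AT^{-A}$ on $\cB$ for every $A$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{parameters} with $j=1$ to $La$. We obtain $\beta$ with $L\tilde a\equiv0$. The form $\alpha_1:=\alpha-\sd_0\sd_1\beta$ has fibre part $\tilde a$, and so
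\[
\Omega^2\wedge\alpha_1\equiv e_n\wedge c_1+\bar e_n\wedge c_2+e_n\wedge\bar e_n\wedge c_3,
\]
where $c_1$ and $c_2$ are moderate of degree $m+3$. Applying $\sd_i$ and comparing the coefficients of $e_n$ and $\bar e_n$ shows that $\sd_i^Xc_1\equiv\sd_i^Xc_2\equiv0$. Lemma \ref{parameters} with $j=2$ gives $c_l\equiv L^2\sd_0^X\sd_1^X\beta_l$ for $l=1,2$. Put
\[
\tilde\alpha:=\alpha_1-\sd_0\sd_1(e_n\wedge\beta_1+\bar e_n\wedge\beta_2).
\]
This form is moderate and has fibre part $\tilde a$. It satisfies $\sd_i\tilde\alpha\equiv0$, and $\Omega^2\wedge\tilde\alpha\equiv e_n\wedge\bar e_n\wedge c$ for some moderate $c$ of degree $m+2$.

For a form on $\cB\times X$, let $\int_X$ denote the integral over $X$ of its components of top fibre degree. The result is a form on $\cB$, and $\cU=\epsilon_m\int_XU\tilde\alpha\wedge J\tilde\alpha$. By Stokes' formula, $\int_X$ commutes with $d_0$ and $d_1$ on products $\alpha'\wedge J\alpha''$ of moderate forms. Two applications of \eqref{Leibniz}, together with \eqref{Laplace}, give
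\begin{equation}\label{Laplacian}
-\tfrac14\Delta\cU\;e_n\wedge\bar e_n=d_0d_1\cU\equiv\epsilon_m\int_X\Omega\wedge\tilde\alpha\wedge J\tilde\alpha.
\end{equation}

To determine the sign, write $c=L^2c'$ pointwise, so that $\|c'\|\lesssim\|c\|$. Put $\alpha':=\tilde\alpha-e_n\wedge\bar e_n\wedge c'$. Then
\[
\Omega\wedge\tilde\alpha\wedge J\tilde\alpha-\Omega\wedge\alpha'\wedge J\alpha'=e_n\wedge\bar e_n\wedge(L\tilde a\wedge Jc'+c'\wedge JL\tilde a),
\]
so we may replace $\tilde\alpha$ by $\alpha'$ in \eqref{Laplacian}. By construction, $\Omega^2\wedge\alpha'$ is negligible.

The total space has $m+1$ pairs of generators, so an $m$-form is primitive for $\Omega$ exactly when it is annihilated by $\Omega^2$. The component of $\alpha'$ orthogonal to the primitive forms therefore has norm $\lesssim|\Omega^2\wedge\alpha'|_\Omega$. By \eqref{HR}, applied to $\Omega$,
\[
\epsilon_m\,\Omega\wedge\alpha'\wedge J\alpha'\geq-C|\Omega^2\wedge\alpha'|_\Omega^2\,\Omega^{m+1}.
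\]
In view of (I), the right-hand side has integral $O_A(T^{-A})$ over $X$.
\end{proof}

\section{Proof of Theorem \ref{weighted}}\label{proof section}

\subsection*{Solutions as closed forms}
Let $\lambda:=\log T$. For real $|\xi|\leq3$, define
\[
\mathbf p:=\lambda(\eta-\xi),\qquad\mathbf q:=-\frac1{2\lambda}\Big(y'+y_n\int_0^1\nabla P\big(\xi+r(\eta-\xi)\big)dr\Big),
\]
and $w:=\frac12(\mathbf p+\mathbf q,\,i\mathbf p-i\mathbf q)\in\C^m$. By \eqref{G},
\begin{equation}\label{Morse}
W:=\tfrac12\big(y'\cdot\xi+y_nP(\xi)\big)-G(y)=\mathbf p\cdot\mathbf q=\sum_{k=1}^mw_k^2.
\end{equation}
For fixed $\xi$ and $y_n$, the map $(y',\eta)\mapsto w$ is a polynomial automorphism of $\C^m$. Thus $W$ has a single, non-degenerate critical point on each fibre, whatever the Hessian of $P$. This is the reason for introducing $\eta$.

Let $\varphi$ be a real bump function on $\C^m$ that equals one on the unit ball, and put
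\[
\Gamma_\xi:=\varphi(w/\lambda)\,e^{-2|w|^2}\bigwedge_{k=1}^m(dw_k-d\bar w_k).
\]
The differentials are taken in all the $y$ variables, including $y_n$. This form is supported where $|\eta|\lesssim1$ and $|y'|\lesssim\lambda^2+|y_n|$, which is far from the boundary of $X$. For $\hat f$ supported in $\{|\xi|\leq2\}$, define
\[
\alpha[f]:=\int\hat f(\xi)e^{i(x'\cdot\xi+tP(\xi))}\,\Gamma_\xi\,d\xi,
\]
and let $a[f]$ be its fibre part.

\begin{lemma}\label{form}
Let $\hat f$ and $\hat f_1$ be supported in $\{|\xi|\leq2\}$.
\begin{enumerate}
\item[(i)] If $\|f\|_2\lesssim1$, then $\alpha[f]$ is moderate and $\sd_0\alpha[f]\equiv\sd_1\alpha[f]\equiv0$.
\item[(ii)] There is a constant $c_T\sim1$ such that $\epsilon_m\int_Xa[f]\wedge Ja[f_1]=c_T\int f\bar f_1$ for all $z\in\cB$.
\item[(iii)] If $|y_n|\leq1$, then $\int_XU^{\pm1}|a[f]|_\omega^2\,dV\lessapprox\int|e^{itP(D)}f(x')|^2u(x',t)^{\pm1}dx'$.
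\end{enumerate}
\end{lemma}

\begin{proof}
(i) Moderateness follows from Plancherel's theorem in $x'$. After factoring out $e^{i(x'\cdot\xi+tP(\xi))}$, the operators $\sd_0$ and $\sd_1$ act on $\Gamma_\xi$ as $\bar\partial+\partial W\wedge$ and $\partial+\overline{\partial W}\wedge$. In one variable, the form $e^{-2|w|^2}(dw-d\bar w)$ is annihilated by both $\bar\partial+2w\,dw\wedge$ and $\partial+2\bar w\,d\bar w\wedge$. Since $w$ is holomorphic in $y$, \eqref{Morse} shows that only the terms in which $\varphi$ is differentiated survive. These are supported where $e^{-2|w|^2}\leq T^{-2\log T}$, so they are negligible.

(ii) We have $(dw_k-d\bar w_k)\wedge J(dw_k-d\bar w_k)=2\,dw_k\wedge d\bar w_k$. Changing variables to $w$, the integral of $\epsilon_m\Gamma_\xi\wedge J\Gamma_\xi$ over $(y',\eta)$ equals
\[
c_T:=2^m\int_{\C^m}\varphi(w/\lambda)^2e^{-4|w|^2}.
\]
This does not depend on $\xi$ or $z$. Now apply Plancherel's theorem in $x'$.

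(iii) When $|y_n|\leq1$, the form $a[f]$ is supported where $|y|\lesssim\lambda^2$. There $U\approx u(x',t)$ by \eqref{temperate}. In degree $m$, the density $|a|_\omega^2\,dV$ is unchanged when $\omega$ is multiplied by a positive scalar. So (III) gives $|a[f]|_\omega^2\,dV\approx|a[f]|^2$, with the Euclidean norm on the right.

For fixed $y$, each $\xi$-derivative of $\Gamma_\xi$ is bounded by a power of $\lambda$. Hence $a[f](\cdot,y)=k_y*e^{itP(D)}f$ for a kernel satisfying $|k_y(x')|\lessapprox(1+|x'|)^{-4n}$. Apply \eqref{convolution} and integrate in $(y',\eta)$.
\end{proof}

\subsection*{Recovering the weighted mass}
Let $f$ be as in Theorem \ref{weighted}, with $\|f\|_2=1$, and put
\[
I(t):=\int|e^{itP(D)}f(x')|^2u(x',t)\,dx'\geq T^{-1}.
\]
Apply Proposition \ref{superharmonic} to $\alpha[f]$, obtaining $\beta$, $\tilde a$ and $\cU$. As $L\tilde a\equiv0$, the non-primitive part of $\tilde a$ has norm $O_A(T^{-A})$. Therefore \eqref{HR} gives
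\begin{equation}\label{positive}
\cU\equiv\int_XU|\tilde a|_\omega^2\,dV\geq0.
\end{equation}

\begin{lemma}\label{trace}
If $z=(t,y_n)\in\cB$ and $|y_n|\leq1$, then $\cU(z)\approx I(t)$.
\end{lemma}

\begin{proof}
Errors of size $O_A(T^{-A})$ can be absorbed throughout, because $I(t)\geq T^{-1}$.

For the upper bound, note that $\sd_0^X\sd_1^X(U\tilde a)\equiv L\tilde a\equiv0$. Two applications of Stokes' formula give $\int_XU\tilde a\wedge J\sd_0^X\sd_1^X\beta\equiv0$, and so
\[
\cU\equiv\epsilon_m\int_XU\tilde a\wedge Ja[f].
\]
By \eqref{Weil} and Cauchy--Schwarz, the modulus of the right-hand side is at most
\[
\Big(\int_XU|\tilde a|_\omega^2\,dV\Big)^{1/2}\Big(\int_XU|a[f]|_\omega^2\,dV\Big)^{1/2}.
\]
Now \eqref{positive} and Lemma \ref{form}(iii) yield $\cU(z)\lessapprox I(t)$.

For the lower bound, fix $t$. Let $\chi_1$ be a real bump function equal to one on the unit ball and supported in its double. Define $f_1$ by
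\[
e^{itP(D)}f_1:=\chi_1(D)\big(u(\cdot,t)\,e^{itP(D)}f\big).
\]
Then $\|f_1\|_2\lesssim1$ and $\int f\bar f_1=I(t)$. By Lemma \ref{form}(iii) and \eqref{convolution},
\[
\int_XU^{-1}|a[f_1]|_\omega^2\,dV\lessapprox I(t).
\]
Since $\sd_i^Xa[f_1]\equiv0$, Lemma \ref{form}(ii) and Stokes' formula give
\[
c_TI(t)=\epsilon_m\int_Xa[f]\wedge Ja[f_1]\equiv\epsilon_m\int_X\tilde a\wedge Ja[f_1].
\]
Cauchy--Schwarz and \eqref{positive} now yield $I(t)\lessapprox\cU(z)$.
\end{proof}

\subsection*{Conclusion}
By Proposition \ref{superharmonic} and \eqref{positive}, the function
\[
\cV(z):=\cU(z)+T^{-5}(200T^2-|z|^2)
\]
is non-negative and superharmonic on $\cB$. By Lemma \ref{trace}, $\cV(z)\approx I(t)$ when $|y_n|\leq1$.

Let $\zeta\geq0$ be a bump function at scale $T$, equal to one on $B(0,4T)$ and supported in $B(0,5T)$. By \eqref{tube}, $\psi_T=-\Delta(\zeta\Phi_T)+O(T^{-2})$ on $B(0,5T)$. Integrating by parts and using $-\Delta\cV\geq0$, we find that
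\begin{align*}
\int\cV\psi_T&\lesssim\log T\int\zeta\,(-\Delta\cV)+T^{-2}\int_{B(0,5T)}\cV\\
&\lesssim\frac{\log T}{T^2}\int_{B(0,5T)}\cV\;\lesssim\;T\log T\cdot\cV(0).
\end{align*}
The last step is the mean value inequality. It follows that $\int_{-T}^TI(t)\,dt\lessapprox T\,I(0)$. This proves Theorem \ref{weighted}, and with it Theorems \ref{main} and \ref{square}. \qed

\begin{thebibliography}{99}

\bibitem{Alesker} S. Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. \textbf{127} (2003), 1--35.

\bibitem{Baston} R. J. Baston, \emph{Quaternionic complexes}, J. Geom. Phys. \textbf{8} (1992), 29--52.

\bibitem{BT76} E. Bedford and B. A. Taylor, \emph{The Dirichlet problem for a complex Monge--Amp\`ere equation}, Invent. Math. \textbf{37} (1976), 1--44.

\bibitem{BT82} \bysame, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982), 1--40.

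\bibitem{Berndtsson} B. Berndtsson, \emph{Curvature of vector bundles associated to holomorphic fibrations}, Ann. of Math. (2) \textbf{169} (2009), 531--560.

\bibitem{Bourgain} J. Bourgain, \emph{Besicovitch type maximal operators and applications to Fourier analysis}, Geom. Funct. Anal. \textbf{1} (1991), 147--187.

\bibitem{BG} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem{CKZ} A. Carbery, C. Kenig and S. Ziesler, \emph{Restriction for flat surfaces of revolution in $\R^3$}, Proc. Amer. Math. Soc. \textbf{135} (2007), 1905--1914.

\bibitem{CZ} A. Carbery and S. Ziesler, \emph{Restriction and decay for flat hypersurfaces}, Publ. Mat. \textbf{46} (2002), 405--434.

\bibitem{CV} S. Cecotti and C. Vafa, \emph{Topological--anti-topological fusion}, Nuclear Phys. B \textbf{367} (1991), 359--461.

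\bibitem{Chernoff} P. R. Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. \textbf{12} (1973), 401--414.

\bibitem{CS} S. Craig and B. Stovall, \emph{End-line Fourier restriction for hyperbolic surfaces in three dimensions}, arXiv:2611.17553.

\bibitem{DW} C. Demeter and S. Wu, \emph{Restriction and decoupling estimates for the hyperbolic paraboloid in $\R^3$}, arXiv:2505.09037.

\bibitem{Gromov} M. Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory}, J. Differential Geom. \textbf{33} (1991), 263--292.

\bibitem{GLX} S. Guo, D. Liu and Y. Xi, \emph{Restriction estimates for surfaces with negative curvature in $\R^3$}, arXiv:2606.16766.

\bibitem{HI} J. Hickman and M. Iliopoulou, \emph{Sharp $L^p$ estimates for oscillatory integral operators of arbitrary signature}, Math. Z. \textbf{301} (2022), 1143--1189.

\bibitem{HR} J. Hickman and K. M. Rogers, \emph{New Kakeya estimates using the polynomial Wolff axioms}, arXiv preprint, January 2019.

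\bibitem{HRZ} J. Hickman, K. M. Rogers and R. Zhang, \emph{Improved bounds for the Kakeya maximal conjecture in higher dimensions}, Amer. J. Math. \textbf{144} (2022), 1511--1560.

\bibitem{Huybrechts} D. Huybrechts, \emph{Complex geometry: an introduction}, Universitext, Springer, 2005.

\bibitem{KT} N. H. Katz and T. Tao, \emph{New bounds for Kakeya problems}, J. Anal. Math. \textbf{87} (2002), 231--263.

\bibitem{Li} J. Li, \emph{$L^2$ affine Fourier restriction theorems for smooth surfaces in $\R^3$}, Indiana Univ. Math. J.

\bibitem{Oberlin} D. M. Oberlin, \emph{A uniform Fourier restriction theorem for surfaces in $\R^d$}, Proc. Amer. Math. Soc. \textbf{140} (2012), 263--265.

\bibitem{OpenAI} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, preprint, October 25, 2026.

\bibitem{Sjolin} P. Sj\"olin, \emph{Fourier multipliers and estimates of the Fourier transform of measures carried by smooth curves in $\R^2$}, Studia Math. \textbf{51} (1974), 169--182.

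\bibitem{Stein} E. M. Stein, \emph{Some problems in harmonic analysis}, Proc. Sympos. Pure Math. \textbf{35}, Part 1, Amer. Math. Soc., 1979, 3--20.

\bibitem{Tao} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. \textbf{96} (1999), 363--375.

\bibitem{Verbitsky} M. Verbitsky, \emph{Hyperk\"ahler manifolds with torsion, supersymmetry and Hodge theory}, Asian J. Math. \textbf{6} (2002), 679--712.

\bibitem{WW} D. Wan and W. Wang, \emph{On quaternionic Monge--Amp\`ere operator, closed positive currents and Lelong--Jensen type formula on quaternionic space}, arXiv:1401.5291.

\bibitem{WZ} H. Wang and J. Zahl, \emph{Volume estimates for unions of convex sets, and the Kakeya set conjecture in three dimensions}, arXiv:2502.17655.

\bibitem{XWang} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective}, arXiv:2611.30274.

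\bibitem{Witten} E. Witten, \emph{Supersymmetry and Morse theory}, J. Differential Geom. \textbf{17} (1982), 661--692.

\bibitem{Wolff} T. Wolff, \emph{An improved bound for Kakeya type maximal functions}, Rev. Mat. Iberoamericana \textbf{11} (1995), 651--674.

\bibitem{Zahl} J. Zahl, \emph{New Kakeya estimates using Gromov's algebraic lemma}, Adv. Math. \textbf{380} (2021), 107596.

\bibitem{Hyp} \emph{Fourier restriction for the hyperbolic paraboloid in three dimensions}, arXiv:2612.41542.

\bibitem{Rough} \emph{Local smoothing for wave equations with rough coefficients}, arXiv:2612.42675.

\end{thebibliography}

\end{document}
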